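\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[margin=2.8cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{rem}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bbE}{\mathbb E}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bE}{\mathbf E}
\newcommand{\bP}{\mathbf P}
\newcommand{\ind}{\mathbf 1}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\go}{\omega}
\newcommand{\gb}{\beta}
\newcommand{\gs}{\sigma}
\newcommand{\gL}{\Lambda}
\DeclareMathOperator{\var}{Var}
\DeclareMathOperator{\cov}{Cov}
\DeclareMathOperator{\dist}{dist}

\title[Tails of the free energy of directed polymers]{Fractional moments and the two tails of the free energy for directed polymers in every dimension}
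\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The scaling theory of directed polymers in dimension $1+d$ predicts that the fluctuation exponent $\chi$ determines both tails of the free energy. The upper tail should have exponent $1/(1-\chi)$ and the lower tail exponent $(d+1)/(1-\chi)$. We prove a form of these relations for a random walk with Gaussian steps in a Gaussian environment, in every dimension and at every temperature, with no unproved hypothesis. We first show that the growth rate of the fractional moments of the partition function determines the variance of the free energy, up to logarithms. We then compute the cost of upper deviations up to logarithms, and the cost of lower deviations up to a subpolynomial factor, from just above the standard deviation to the linear scale. For short range environments in dimensions $1+1$ and $1+2$, the second cost is the $(d+1)$-th power of the first over the whole range. In higher dimension, and for power law correlations, a second mechanism competes with this one, and we locate the crossover.
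\end{abstract}

\maketitle

\section{Introduction}

\subsection{The model}
We consider a directed polymer in discrete time and continuous space, as in the works of Petermann \cite{Pe} and M\'ejane \cite{Me}. We allow the power law spatial correlations studied by Lacoin \cite{La,La2} for the Brownian polymer.

Fix $d\ge1$ and $\gb>0$. The environment is a sequence $(\go_k)_{k\ge1}$ of independent, centered, stationary Gaussian fields on $\R^d$ with continuous trajectories. Its law is denoted by $\bbP$. The covariance $Q(x):=\bbE[\go_k(0)\go_k(x)]$ satisfies $Q(0)=1$ and, for some $\kappa\in(0,d]$,
\begin{equation}\label{eq:Q}
0\le Q(x)\le C(1+|x|)^{-\kappa},\qquad \int_{|x|\le r}Q(x)\dd x\ge c\,r^{d-\kappa}\quad\text{for } r\ge1 .
\end{equation}
If $Q(x)\asymp(1+|x|)^{-\theta}$, this holds with $\kappa=\min(\theta,d)$. If $Q$ is non-negative with compact support, it holds with $\kappa=d$. We call $\kappa=d$ the {\sl short range} case. Throughout, $c$ and $C$ are positive constants that depend only on $d$, $\gb$ and $Q$, and may change from line to line.

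For $m<n$, let $\bP_{m,n}^{x,y}$ be the law of a random walk $S$ with standard Gaussian steps, conditioned on $S_m=x$ and $S_n=y$. The partition function is
\begin{equation}
W_{m,n}(x,y):=\bE_{m,n}^{x,y}\Big[\exp\Big(\gb\sum_{m<k<n}\go_k(S_k)\Big)\Big],\qquad W_n:=W_{0,n}(0,0).
\end{equation}
The polymer measure is obtained by weighting $\bP_{m,n}^{x,y}$ with this exponential and normalizing. The environment $(\go_k(\cdot+a+bk))_k$ has law $\bbP$ for all $a,b\in\R^d$. Hence $(x,y)\mapsto W_{m,n}(x,y)$ is a stationary field on $\R^{2d}$. We refer to this as {\sl shear invariance}.

Condition on $S_n$ in $W_{n+m}$, and use Jensen's inequality and shear invariance. This shows that $\bbE\log W_n$ is superadditive, and that $\bbE W_n^p$ is supermultiplicative for $p\in(0,1]$. We can thus define the quenched free energy $f:=\lim n^{-1}\bbE\log W_n$, and set
\begin{equation}
L_{m,n}(x,y):=\log W_{m,n}(x,y)-(n-m)f,\qquad L_n:=L_{0,n}(0,0),\qquad \gs_n:=1+\sqrt{\var L_n}.
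\end{equation}
Superadditivity gives $\bbE L_n\le0$. The growth rate of the fractional moments is
\begin{equation}\label{eq:psi}
\psi(p):=\lim_{n\to\infty}\frac1n\log\bbE e^{pL_n}=\sup_{n\ge1}\frac1n\log\bbE e^{pL_n},\qquad p\in(0,1].
\end{equation}
The number $\psi(1)$ is the difference between the annealed and quenched free energies. Very strong disorder means $\psi(1)>0$.

\subsection{Scaling predictions and earlier work}
Fractional moments were used in \cite{CV} and \cite{La} to prove very strong disorder at all temperatures in dimensions $1+1$ and $1+2$. As discussed in the introduction of \cite{La}, the next problem is to describe the fluctuations in this phase. One expects $\gs_n\approx n^\chi$. The value $\chi=1/3$ is predicted for $d=1$, and there is no accepted formula for $d\ge2$.

Whatever its value, $\chi$ should govern the deviations of $L_n$. In the short range case the predictions are
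\begin{equation}\label{eq:pred}
\psi(p)\approx p^{\frac1\chi},\qquad -\log\bbP(L_n>xn^\chi)\approx x^{\frac1{1-\chi}},\qquad -\log\bbP(L_n<-xn^\chi)\approx x^{\frac{d+1}{1-\chi}} .
\end{equation}
The first two come from Zhang's replica argument, see \cite{HZ}. The upper tail was tested numerically for $d\le3$ by Monthus and Garel \cite{MG1}. For the lower tail we refer to \cite{MG2,KK}. When $d=1$ and $\chi=1/3$, one recovers the exponents $3/2$ and $3$ of the Tracy--Widom law.

For $d=1$, such tail estimates are known in exactly solvable models, see for instance \cite{CG}. Ganguly and Hegde \cite{GH} derived the exponents $3/2$ and $3$ for general planar last passage percolation. They assume curvature and concentration at the scale $n^{1/3}$. In general dimension, deviations of linear size have been studied, for example in \cite{CH,BA}.

One obstacle to proving relations between exponents is that they require two estimates at the same scale: concentration, and a lower bound on fluctuations. That the two scales agree is a hypothesis in Chatterjee's proof of the relation between $\chi$ and the wandering exponent \cite{Cha}. See \cite{AB} for recent fluctuation bounds in first passage percolation. For the Sherrington--Kirkpatrick model, Aronow and Lopatto \cite{AL} recently obtained concentration at the scale of the standard deviation from a log-concavity property, and used it to pass from fractional moments to the variance. An argument of this type is our starting point.

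\subsection{Presentation of the results}
We do not assume that $\chi$ exists. In place of $t^\chi$ we use the function
\begin{equation}\label{eq:s}
s(t):=\inf\{s\ge1:\ \psi(1/s)\le1/t\},\qquad t>0 .
\end{equation}
Our first result says that $s$, which is defined from an infinite volume quantity, gives the size of the fluctuations in finite volume.

\begin{theorem}\label{th:var}
For all $n\ge2$,
\begin{equation}\label{eq:var}
c\,\frac{s(n)}{\sqrt{\log n}}\le\gs_n\le C s(n)\log n,\qquad 0\le-\bbE L_n\le C\gs_n\log n .
\end{equation}
\end{theorem}

For $u\ge s(n)$, let $N=N(n,u)\ge1$ be the solution of
\begin{equation}\label{eq:N}
N\,s(n/N)=u .
\end{equation}
Section \ref{sec:gauss} shows that it exists and is unique. If the polymer is cut into $N$ pieces, and each of them deviates by its typical amount in the same direction, the total deviation is $u$.

\begin{theorem}\label{th:up}
For all $n\ge2$ and $s(n)\le u\le n$,
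\begin{equation}
\tfrac14N(n,u)\le-\log\bbP(L_n>u)\le C(\log n)^2N(n,u).
\end{equation}
\end{theorem}

Our main result concerns the lower tail. Set
\begin{equation}\label{eq:M}
M(n,u):=\min\Big\{N(n,u)^{d+1},\ u^{2+\kappa/2},\ u^{2+\kappa/2}\,n^{\kappa/2-1}\Big\}.
\end{equation}

\begin{theorem}\label{th:low}
For $n$ large enough and $s(n)(\log n)^5\le u\le n$,
\begin{equation}\label{eq:low}
(\log n)^{-C}M(n,u)\le-\log\bbP(L_n<-u)\le e^{C\sqrt{\log n}\,\log\log n}\,M(n,u).
\end{equation}
\end{theorem}

Each term in \eqref{eq:M} corresponds to a way of lowering the free energy.
\begin{itemize}
\item In the first, each of about $N^{d+1}$ space-time cells within reach of the polymer has an unfavorable fluctuation of typical size.
\item In the second, the environment is made very negative at the first step, on a ball of radius $\sqrt u$.
\item In the third, its mean is lowered by $u/n$ in a tube of length $n$ and radius $\sqrt{nu}$.
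\end{itemize}
The theorem shows that no other mechanism is substantially cheaper.

In low dimension, one obtains a relation between the two tails in which neither $\chi$ nor $\psi$ appears.

\begin{cor}\label{cor:12}
Let $d\in\{1,2\}$ and $\kappa=d$. Uniformly in $s(n)(\log n)^5\le u\le n$,
\begin{equation}\label{eq:power}
-\log\bbP(L_n<-u)=\big(-\log\bbP(L_n>u)\big)^{d+1}\,n^{o(1)} .
\end{equation}
For $d\ge3$ and $\kappa=d$, the same holds in the part of this range where $N(n,u)^{d+1}\le u^{2+d/2}$.
\end{cor}

In the language of exponents, the results read as follows.

\begin{cor}\label{cor:exp}
Let $\chi\ge0$. With the conventions $\log0=-\infty$ and $1/0=\infty$,
\begin{equation}
\lim_{n\to\infty}\frac{\log\gs_n}{\log n}=\chi\qquad\Longleftrightarrow\qquad\lim_{p\to0}\frac{\log\psi(p)}{\log p}=\frac1\chi .
\end{equation}
When this holds, we have $\chi\le1/2$ and, for every $a\in(\chi,1]$,
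\begin{equation}
-\log\bbP(L_n>n^a)=n^{\frac{a-\chi}{1-\chi}+o(1)},\qquad-\log\bbP(L_n<-n^a)=n^{\gamma(a)+o(1)},
\end{equation}
where
\begin{equation}
\gamma(a):=\min\Big\{(d+1)\frac{a-\chi}{1-\chi},\ \Big(2+\frac\kappa2\Big)a-\Big(1-\frac\kappa2\Big)_+\Big\}.
\end{equation}
\end{cor}

\begin{rem}\rm
For short range environments with $\chi>0$, this is \eqref{eq:pred} with $x=n^{a-\chi}$. It holds for all $a$ when $d\le2$, and for $a$ below an explicit threshold when $d\ge3$. Long range correlations can change the answer. If $\theta<\min(2,d)$ and $\chi$ takes the Flory value $(2-\theta)/(4+\theta)$, the lower tail exponent is $2+\theta/2$, whatever the dimension.
\end{rem}

\begin{rem}\rm
We do not prove that $\chi$ exists, that it is positive for $d\ge2$ in the short range case, or that it is independent of $\gb$ in the strong disorder phase. Because of the subpolynomial factors, our estimates do not identify the tail exponents when $x$ is a large constant in \eqref{eq:pred}. The proofs use the Gaussian law of both the steps and the environment.
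\end{rem}

\subsection{Organization of the paper}
Section \ref{sec:prel} collects Gaussian inequalities and coarse graining estimates. Section \ref{sec:var} establishes a log-concavity property of the law of $L_n$ and proves Theorem \ref{th:var}. Theorem \ref{th:up} is proved in Section \ref{sec:up}. The two bounds of Theorem \ref{th:low} are proved in Sections \ref{sec:low1} and \ref{sec:low2}, and the corollaries in Section \ref{sec:cor}. The use of many parallel routes, and of correlation inequalities over a grid of cells, follows the planar strategy of \cite{GH}.

\section{Preliminary estimates}\label{sec:prel}

\subsection{Gaussian inequalities}\label{sec:gauss}
Let $F$ be a convex function of a standard Gaussian vector, and let $\mathcal N$ be a standard Gaussian variable. We use the following results.
\begin{itemize}
\item[(a)] (Ehrhard \cite{Eh}.) There is a non-decreasing convex function $h$ such that $F$ has the law of $h(\mathcal N)$.
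\item[(b)] (Chen \cite[Theorem 1]{Che}.) If $F$ has all exponential moments, then $p\mapsto p^{-1}\log\bbE e^{pF}$ is convex.
\item[(c)] (Paouris and Valettas \cite{PV}.) There is a universal $c>0$ such that
\begin{equation}\label{eq:PV}
\bbP(F<\bbE F-x)\le2\exp(-cx^2/\var F)\quad\text{for } x\ge0.
\end{equation}
\end{itemize}
These statements apply to $L_n$. Indeed, expand the environment in independent Gaussian coordinates. The conditional expectation of $L_n$ given the first $j$ of them is a convex function of these coordinates, and it converges to $L_n$ together with its exponential moments. In the same way, they apply to sums and averages of the variables $L_{m,n}(x,y)$ and $\go_k(x)$.

We also use two further theorems.
\begin{itemize}
\item[(d)] (Pr\'ekopa \cite{Pr}.) Integrating a log-concave function on $\R^i\times\R^j$ over $\R^j$ gives a log-concave function on $\R^i$.
\item[(e)] (Pitt \cite{Pi}.) A Gaussian vector with non-negative covariances is associated. In particular, decreasing events are positively correlated.
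\end{itemize}
Association is preserved by increasing maps and by limits in law. So (e) applies to partition functions, to their restrictions to sets of paths, and to their suprema over endpoints.

The variable $L_n$ is Lipschitz with constant $\gb\sqrt n$ for the Cameron--Martin norm. Gaussian concentration and Jensen's inequality give
\begin{equation}\label{eq:triv}
\gs_n\le1+\gb\sqrt n,\qquad0\le\psi(p)\le\gb^2p^2/2 .
\end{equation}
By (b), $\psi(p)/p$ is convex. It tends to zero with $p$, so
\begin{equation}\label{eq:mono}
p\mapsto\psi(p)/p^2\quad\text{is non-decreasing on }(0,1].
\end{equation}
By \eqref{eq:psi}, $\psi$ is lower semicontinuous, so the infimum in \eqref{eq:s} is attained. It follows that for $a\ge1$,
\begin{equation}\label{eq:sreg}
\psi(1/s(t))\le1/t,\qquad1\le s(t)\le1+\gb\sqrt t,\qquad s(t)\le s(at)\le\sqrt a\,s(t).
\end{equation}
Hence $N\mapsto Ns(n/N)$ is continuous, strictly increasing and unbounded, and \eqref{eq:N} has a unique solution. This solution is non-increasing in $n$, and
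\begin{equation}\label{eq:Nreg}
u/s(n)\le N(n,u)\le u,\qquad N(n,au)\le a^2N(n,u)\quad\text{for } a\ge1.
\end{equation}

\subsection{Cutting and gluing trajectories}
Let $g_n(x):=(2\pi n)^{-d/2}e^{-|x|^2/2n}$ and
\begin{equation}
Z_{m,n}(x,y):=g_{n-m}(y-x)\,e^{L_{m,n}(x,y)}.
\end{equation}
For $m<k<n$, the Markov property gives
\begin{equation}\label{eq:CK}
Z_{m,n}(x,y)=\int Z_{m,k}(x,z)\,e^{\gb\go_k(z)}Z_{k,n}(z,y)\dd z .
\end{equation}
Moreover,
\begin{equation}\label{eq:cvx}
(x,y)\mapsto\log Z_{m,n}(x,y)+|x|^2+|y|^2\quad\text{is convex.}
\end{equation}
This is immediate if $n-m=1$. Otherwise, it holds because $Z_{m,n}(x,y)e^{(|x|^2+|y|^2)/2}$ is the Laplace transform of a positive measure.

By a {\sl cube} we mean a closed unit cube with vertices in $\Z^d$. Let $B,B'$ be cubes, and center the quadratic terms in \eqref{eq:cvx} at their centers. We find that the supremum of $Z_{m,n}$ over $B\times B'$ is at most $e^{d/2}$ times its maximum over pairs of vertices. Shear invariance and \eqref{eq:psi} then give, for $p\in(0,1]$,
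\begin{equation}\label{eq:sup}
\bbE\Big[\sup_{B\times B'}Z_{0,n}^p\Big]\le Ce^{-p\dist(B,B')^2/2n}\,\bbE e^{pL_n}\le Ce^{-p\dist(B,B')^2/2n+n\psi(p)} .
\end{equation}
Recall also that $\sup_B\go_k$ has Gaussian tails.

The first lemma is the finite volume fractional moment bound of \cite{CV,La}, written for our model.

\begin{lemma}\label{lem:fm}
For $n\ge1$ and $p\in(0,1]$,
\begin{equation}
n\psi(p)\le\log\bbE e^{pL_n}+\frac d2\log\frac np+C .
\end{equation}
\end{lemma}

\begin{proof}
Decompose $Z_{0,kn}(0,0)$ according to the cubes visited at times $n,2n,\dots,(k-1)n$. Bound each factor by its supremum, and use $(\sum a_i)^p\le\sum a_i^p$. Independence and \eqref{eq:sup} give
\[
\bbE\big[Z_{0,kn}(0,0)^p\big]\le\Big(C\,\bbE e^{pL_n}\sum_{B'}e^{-p\dist(B,B')^2/2n}\Big)^k\le\Big(C(n/p)^{d/2}\,\bbE e^{pL_n}\Big)^k,
\]
where $B$ is any fixed cube. Take logarithms, divide by $k$, and let $k\to\infty$.
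\end{proof}

The second lemma controls the paths that go far from the axis. For $0<k<n$, set
\[
Y_n(k,r):=e^{-nf}\,\bE_{0,n}^{0,0}\Big[\exp\Big(\gb\sum_{0<j<n}\go_j(S_j)\Big)\ind_{\{|S_k|>r\}}\Big].
\]

\begin{lemma}\label{lem:exit}
For $r\ge0$ and $p\in(0,1]$,
\begin{equation}
\bbE\big[Y_n(k,r)^p\big]\le C(n/p)^d\exp\Big(n\psi(p)-\frac{pr^2}{16k}\Big).
\end{equation}
\end{lemma}

\begin{proof}
Apply \eqref{eq:CK} at time $k$, and argue as in the previous proof. This gives the bound
\[
Cg_n(0)^{-p}e^{n\psi(p)}\sum_Be^{-p\dist(0,B)^2/2k},
\]
where the sum is over the cubes that meet $\{|z|>r\}$. If $r\ge2\sqrt d$, these cubes satisfy $\dist(0,B)\ge r/2$. The sum is then at most $C(k/p)^{d/2}e^{-pr^2/16k}$. For smaller $r$, the same bound holds with a larger $C$.
\end{proof}

The last lemma goes in the opposite direction. Let $\bar\go_k(z)$ be the average of $\go_k$ over $z+[-\frac12,\frac12]^d$. It is a centered Gaussian variable with a fixed positive variance.

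\begin{lemma}\label{lem:glue}
Let $n\ge2$, $0=t_0<\dots<t_k=n$ and $m_i:=t_i-t_{i-1}$. Almost surely, for all $z_0,\dots,z_k\in\R^d$ with $z_0=z_k=0$,
\begin{equation}
L_n\ge\sum_{i=1}^k\Big(L_{t_{i-1},t_i}(z_{i-1},z_i)-\frac{|z_i-z_{i-1}|^2}{2m_i}\Big)+\gb\sum_{i=1}^{k-1}\bar\go_{t_i}(z_i)-Ck\log n .
\end{equation}
The fields $L_{t_{i-1},t_i}$ and $\go_{t_i}$ that appear here are mutually independent.
\end{lemma}

\begin{proof}
Apply \eqref{eq:CK} at the times $t_i$, restrict the $i$-th integration variable to $z_i+[-\frac12,\frac12]^d$, and use Jensen's inequality. By \eqref{eq:cvx}, the resulting average of $\log Z_{t_{i-1},t_i}$ is at least $\log Z_{t_{i-1},t_i}(z_{i-1},z_i)-d/6$. The normalizations of the Gaussian kernels cost at most $Ck\log n$. Independence holds because the fields depend on disjoint sets of times.
\end{proof}

\section{Proof of Theorem \ref{th:var}}\label{sec:var}

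\subsection{A log-concavity property}
The upper tail of $L_n$ is at least as heavy as a Gaussian tail, by Ehrhard's inequality. We now show that it is at most as heavy as an exponential tail, at the same scale.

In \cite{AL}, log-concavity is obtained by using a transitive symmetry to pin one configuration, and by adding an independent variable. Here the elastic energy is not invariant under translations of the path. However, it is quadratic, so a translation changes it by a linear term only. This turns out to be enough.

\begin{proposition}\label{prop:lc}
Let $G$ be independent of $\go$, with $\bbP(G\le x)=\exp(-e^{-x})$. Then $u\mapsto\bbP(L_n+G>u)$ is log-concave.
\end{proposition}

\begin{proof}
Since $L_1$ is constant and $G$ has a log-concave density, we may assume $n\ge2$. For $x=(x_1,\dots,x_{n-1})\in(\R^d)^{n-1}$, with $x_0=x_n=0$, set
\[
V(x):=\frac12\sum_{k=1}^n|x_k-x_{k-1}|^2,\qquad H(x):=\gb\sum_{k=1}^{n-1}\go_k(x_k),\qquad\mathcal Z:=\int e^{H(x)-V(x)}\dd x .
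\]
The difference $L_n-\log\mathcal Z$ is deterministic, and $H$ is a stationary Gaussian field on $(\R^d)^{n-1}$. We have
\begin{align*}
\bbP(\log\mathcal Z+G>u)&=\bbE\int_u^\infty\mathcal Ze^{-v}\exp(-\mathcal Ze^{-v})\dd v\\
&=\int\dd x\int_u^\infty\dd v\;\bbE\exp\Big(H(x)-V(x)-v-\int e^{H(x+y)-V(x+y)-v}\dd y\Big).
\end{align*}
For fixed $x$, stationarity allows us to replace $H(x+\cdot)$ by $H$. Write $V(x+y)=V(x)+\nabla V(x)\cdot y+V(y)$, and change variables to $w=v+V(x)$. We obtain
\begin{equation}\label{eq:lc}
\bbP(\log\mathcal Z+G>u)=\iint\ind_{\{w\ge u+V(x)\}}\,\Phi(x,w)\dd x\dd w,
\end{equation}
where
\[
\Phi(x,w):=\bbE\exp\Big(H(0)-w-\int e^{H(y)-V(y)-\nabla V(x)\cdot y-w}\dd y\Big).
\]

Since $\nabla V$ is linear, the quantity under this expectation is jointly log-concave in $(x,w,H)$. Replace the integral in $y$ by a Riemann sum over a bounded box. Then only a finite-dimensional Gaussian vector is involved, and Pr\'ekopa's theorem shows that the expectation is log-concave in $(x,w)$. Let the mesh go to zero, and then let the box increase to the whole space. By dominated convergence, with the bound $e^{H(0)-w}$, the function $\Phi$ is log-concave.

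The set $\{w\ge u+V(x)\}$ is convex in $(x,w,u)$. A second application of Pr\'ekopa's theorem, to \eqref{eq:lc}, ends the proof.
\end{proof}

\begin{lemma}\label{lem:shape}
There are universal constants $c\in(0,1)$, $C$ and $C_0$ such that
\begin{equation}\label{eq:conc}
\bbE\exp\big(c|L_n-\bbE L_n|/\gs_n\big)\le2\quad\text{for all } n.
\end{equation}
If $\gs_n\ge C_0$, then also, for all $x\ge0$,
\begin{equation}\label{eq:anti}
\bbP(L_n>\bbE L_n+x\gs_n)\ge e^{-C(1+x)^2},\qquad\bbP(L_n\le\bbE L_n-c\gs_n)\ge c .
\end{equation}
\end{lemma}

\begin{proof}
Write $L_n=h(\mathcal N)$ in law, as in (a), and set $\delta:=h(2)-h(0)$. Convexity gives
\begin{equation}\label{eq:h}
h(z)\ge h(0)+z\delta/2\quad\text{for } z\le0\text{ and for } z\ge2 .
\end{equation}

For $j=1,2$, define $u_j$ by $\bbP(L_n+G>u_j)=e^{-j}$. Since $\frac12\bbP(G>-2)>e^{-1}$, we have $u_1\ge h(0)-2$. Since $\bbP(\mathcal N>2)+\bbP(G>3)<e^{-2}$, we have $u_2\le h(2)+3$. By Proposition \ref{prop:lc},
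\[
\bbP\big(L_n+G>u_1+x(u_2-u_1)\big)\le e^{-1-x}\quad\text{for } x\ge1 .
\]
As $\bbP(G>0)\ge1/2$, this implies
\[
\bbP\big(L_n>h(0)+(1+x)(\delta+5)\big)\le e^{-x}\quad\text{for } x\ge1 .
\]
The lower tail is controlled by \eqref{eq:h} with $z\le0$. Thus $|L_n-h(0)|/(1+\delta)$ has a uniformly bounded exponential moment, and $\gs_n\le C(1+\delta)$.

Conversely, $\delta\le C\gs_n$, because the events $\{L_n\le h(0)\}$ and $\{L_n\ge h(2)\}$ both have probability at least $0.02$. This proves \eqref{eq:conc}.

If $\gs_n\ge C_0$ with $C_0$ large, then $\delta\ge c\gs_n$. Also $\bbE L_n\le h(0)+\gs_n$, since $h(0)$ is a median. The first bound in \eqref{eq:anti} follows from \eqref{eq:h} with $z\ge2$.

Finally, \eqref{eq:conc} bounds the fourth central moment by $C\gs_n^4$. H\"older's inequality then gives $\bbE(\bbE L_n-L_n)_+=\frac12\bbE|L_n-\bbE L_n|\ge c\gs_n$. The second bound in \eqref{eq:anti} follows from the Paley--Zygmund inequality.
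\end{proof}

\subsection{From fractional moments to the variance}

\begin{proof}[Proof of Theorem \ref{th:var}]
Take $p:=c/\gs_n$, with $c$ as in \eqref{eq:conc}. By \eqref{eq:triv}, $\log(n/p)\le C\log n$. Lemma \ref{lem:fm} and \eqref{eq:conc} give
\[
0\le n\psi(p)\le p\,\bbE L_n+C\log n .
\]
This proves the bound on $-\bbE L_n$. Since $\bbE L_n\le0$, it also gives $\psi(p)\le C(\log n)/n$, and we may assume $C\log n\ge1$. By \eqref{eq:mono}, $\psi(p/\sqrt{C\log n})\le1/n$. Therefore $s(n)\le C\gs_n\sqrt{\log n}$.

For the upper bound on $\gs_n$, we may assume $\gs_n\ge C_0$. By \eqref{eq:anti} and the bound on the mean,
\[
\bbP(L_n>\gs_n\log n)\ge e^{-C(\log n)^2}.
\]
Now use \eqref{eq:psi} and \eqref{eq:sreg} with $p=1/s(n)$:
\[
e\ge\bbE e^{L_n/s(n)}\ge\exp\Big(\frac{\gs_n\log n}{s(n)}-C(\log n)^2\Big).
\]
Hence $\gs_n\le Cs(n)\log n$.
\end{proof}

From now on we write $\gL:=\log n$. We will use Theorem \ref{th:var} in the following form: for $1\le m\le n$,
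\begin{equation}\label{eq:use}
c\,s(m)/\sqrt\gL\le\gs_m\le C\gL s(m),\qquad\bbE|L_m|\le C\gL\gs_m\le C\gL^2s(m).
\end{equation}
The case $m=1$ is trivial, as $L_1=-f$.

\section{Proof of Theorem \ref{th:up}}\label{sec:up}

Set $N:=N(n,u)$ and $\ell:=n/N$, so that $u=Ns(\ell)$. Since $N\le u\le n$, we have $\ell\ge1$.

Take $p:=1/(2s(\ell))$. By \eqref{eq:mono}, $\psi(p)\le1/(4\ell)$. Markov's inequality and \eqref{eq:psi} give
\[
\bbP(L_n>u)\le e^{-pu+n\psi(p)}\le e^{-N/2+N/4}=e^{-N/4}.
\]

For the other bound, let $k:=\min(\lceil N\rceil+1,n)$, so that $k\ge2$ and $N\le k\le3N$. Cut $[0,n]$ into $k$ blocks whose lengths differ by at most one. Each length $m$ is at least $\ell/6$. By \eqref{eq:sreg} and \eqref{eq:use}, $s(\ell)\le C\gL\gs_m$. We claim that
\begin{equation}\label{eq:block}
\bbP\big(L_m\ge s(\ell)-C\gL\big)\ge e^{-C\gL^2}.
\end{equation}
If $\gs_m\ge C_0$, this follows from \eqref{eq:anti} and \eqref{eq:use}. If $\gs_m<C_0$, then $s(\ell)$ and $\bbE|L_m|$ are at most $C\gL$, and it follows from Markov's inequality.

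Apply Lemma \ref{lem:glue} with all $z_i=0$. Require the event in \eqref{eq:block} in every block. Require also that $\bar\go_{t_i}(0)\ge A\gL$ at each of the $k-1\ge k/2$ junctions, where $A$ is a large constant. Then $L_n>ks(\ell)\ge u$. These events are independent, so their intersection has probability at least $e^{-Ck\gL^2}$. \qed

\section{Proof of the lower bound in Theorem \ref{th:low}}\label{sec:low1}

In the rest of the paper $n$ is large and $s(n)\gL^5\le u\le n$. In this section we bound $\bbP(L_n<-u)$ from above. The proof has three steps.
\begin{itemize}
\item[(1)] We show that free energies along distant lines are weakly correlated.
\item[(2)] We bound $L_n$ from below by an average of free energies over a wide family of routes.
\item[(3)] We estimate the variance of this average. It is a convex function of the environment, so \eqref{eq:PV} applies.
\end{itemize}

\subsection{Decay of correlations}
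For $m\le n$, set
\begin{equation}\label{eq:r}
r_m:=\gL^2\sqrt{m\,s(m)} .
\end{equation}

\begin{lemma}\label{lem:cov}
Consider the straight lines from $(0,x)$ to $(m,y)$ and from $(0,x')$ to $(m,y')$. Suppose that at every time in $[0,m]$ they are at distance at least $R\ge4r_m$. Then
\[
\cov\big(L_{0,m}(x,y),L_{0,m}(x',y')\big)\le Cm(1+R)^{-\kappa}+n^{-d}.
\]
\end{lemma}

\begin{proof}
Write $s=s(m)$. For the polymer from $(0,0)$ to $(m,0)$, the quenched probability of $\{|S_k|>r_m\}$ is $Y_m(k,r_m)e^{-L_m}$. By \eqref{eq:PV} and \eqref{eq:use},
\[
\bbP(L_m<-\gL^3s)\le2e^{-c\gL^4}.
\]
By Lemma \ref{lem:exit} with $p=1/s$,
\[
\bbP\big(Y_m(k,r_m)>e^{-2\gL^3s}\big)\le Cn^{2d}e^{2\gL^3-\gL^4/16}.
\]
Sum over $k$ and use shear invariance. Averaged over the environment, the probability that a polymer moves more than $r_m$ away from its straight line is at most $e^{-\gL^3/2}$.

Let $\go'$ be an independent copy of $\go$, and set $\go^\rho:=\rho\go+\sqrt{1-\rho^2}\,\go'$. The Gaussian covariance identity (see \cite{HPS}) reads
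\[
\cov\big(L_{0,m}(x,y),L_{0,m}(x',y')\big)=\gb^2\int_0^1\bbE\Big\langle\sum_{0<k<m}Q(S_k-S'_k)\Big\rangle_\rho\dd\rho .
\]
Under $\langle\cdot\rangle_\rho$, the path $S$ is a polymer from $x$ to $y$ in $\go$, and $S'$ is an independent polymer from $x'$ to $y'$ in $\go^\rho$. If both stay within $r_m$ of their lines, then $|S_k-S'_k|\ge R/2$ and we use \eqref{eq:Q}. Otherwise we use $Q\le1$.
\end{proof}

\subsection{A family of routes}
Set $v:=u/\gL^4$, so that $v\ge s(n)$. Let $\delta(k):=\min(k,n-k)$.

We first cut $[0,n]$ at the points $2^j$ and $n-2^j$, for $1\le2^j\le n/4$. This gives two unit intervals at the ends, which we keep as blocks, and at most $C\gL$ other intervals. If $I$ is one of the latter and has length $t$, then $\delta\ge t/6$ on $I$. Write $N_t:=N(t,v)$, and subdivide $I$ as follows.
\begin{itemize}
\item If $N_t\le t$, use $\lceil N_t\rceil$ blocks whose lengths differ by at most one. By \eqref{eq:N} and \eqref{eq:sreg}, each length $m$ satisfies
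\begin{equation}\label{eq:mesh}
m\le2t/N_t,\qquad s(m)\le2v/N_t .
\end{equation}
\item If $N_t>t$, use blocks of length one. There are $t<N_t\le v$ of them.
\end{itemize}
Let $0=t_0<\dots<t_k=n$ be the resulting partition, with block lengths $m_i$. In both cases, an interval $I$ contributes at most $Cv$ to $\sum_is(m_i)$. Hence
\begin{equation}\label{eq:budget}
k\le\sum_{i=1}^ks(m_i)\le Cv\gL .
\end{equation}

For $\zeta$ in the unit ball of $\R^d$, set $z_i(\zeta):=\sqrt{v\delta(t_i)}\,\zeta$. By the Cauchy--Schwarz inequality,
\[
\sum_{i=1}^k\frac{|z_i-z_{i-1}|^2}{m_i}\le v\sum_{j=1}^n\big(\sqrt{\delta(j)}-\sqrt{\delta(j-1)}\big)^2\le Cv\gL .
\]
Let $\mathsf E$ denote the average over $\zeta$, uniform in the unit ball, and define
\begin{equation}\label{eq:F}
F:=\sum_{i=1}^k\mathsf E\big[L_{t_{i-1},t_i}(z_{i-1},z_i)\big]+\gb\sum_{i=1}^{k-1}\mathsf E\big[\bar\go_{t_i}(z_i)\big].
\end{equation}
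Averaging Lemma \ref{lem:glue} over $\zeta$ gives $L_n\ge F-Cv\gL^2$. By shear invariance, \eqref{eq:use} and \eqref{eq:budget}, we have $\bbE F\ge-Cv\gL^3$. Since $u=v\gL^4$, we conclude that
\begin{equation}\label{eq:incl}
\{L_n<-u\}\subset\{F<\bbE F-u/2\}.
\end{equation}

\subsection{Control of the variance}
The terms in \eqref{eq:F} are independent. Blocks of length one contribute constants to the first sum.

Consider a block of length $m\ge2$, inside an interval $I$ of length $t$. Set $\varphi:=\sqrt{vt/6}$. On this block, the lines given by $\zeta$ and $\zeta'$ stay at distance at least $\varphi|\zeta-\zeta'|$. For independent uniform $\zeta,\zeta'$, this quantity is less than $4r_m$ with probability at most $C(r_m/\varphi)^d$. In that case we bound the covariance by $\gs_m^2$, and otherwise we use Lemma \ref{lem:cov}. Since $\kappa\le d$ and $c\le\varphi\le n$, the average of $(1+\varphi|\zeta-\zeta'|)^{-\kappa}$ is at most $C\gL\varphi^{-\kappa}$. The variance of the term of this block is therefore at most
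\[
C\gs_m^2(r_m/\varphi)^d+C\gL m\varphi^{-\kappa}.
\]
By \eqref{eq:use} and \eqref{eq:mesh}, we have $\gs_m\le C\gL v/N_t$ and $r_m/\varphi\le C\gL^2/N_t$.

Similarly, \eqref{eq:Q} shows that each term of the second sum with $t_i\in I$ has variance at most $C\gL\varphi^{-\kappa}$. The total contribution of $I$ to $\var F$ is thus at most
\[
\gL^C\big(v^2N_t^{-(d+1)}+v^{-\kappa/2}\,t^{1-\kappa/2}\big).
\]
By \eqref{eq:Nreg}, $N_t\ge N(n,v)\ge\gL^{-8}N(n,u)$. Also $t^{1-\kappa/2}\le\max(1,n^{1-\kappa/2})$. Summing over the intervals, we get
\[
\var F\le\gL^Cu^2/M(n,u).
\]
By \eqref{eq:PV} and \eqref{eq:incl}, $\bbP(L_n<-u)\le2\exp(-\gL^{-C}M(n,u))$.

To remove the factor $2$, note that \eqref{eq:use} and Markov's inequality give
\begin{equation}\label{eq:small}
\bbP(L_n<-u)\le C\gL^{-3}\le1/16 .
\end{equation}
Since $\min(1/2,2e^{-x})\le e^{-x/2}$, the lower bound in \eqref{eq:low} follows. \qed

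\section{Proof of the upper bound in Theorem \ref{th:low}}\label{sec:low2}

We now construct environments for which $L_n<-u$. It is enough to act inside a tube. For an integer $1\le t\le n/2$, set
\begin{equation}\label{eq:w}
w:=8\sqrt{tu},\qquad\mathcal O:=\sum_{k=1}^tY_n(k,w).
\end{equation}
The variable $\mathcal O$ bounds the contribution to $e^{L_n}$ of the paths that leave the ball of radius $w$ by time $t$. It is increasing in $\go$. Apply Lemma \ref{lem:exit} with $p=1/s(n)$, and recall that $pu\ge\gL^5$:
\begin{equation}\label{eq:O}
\bbP(\mathcal O>e^{-2u})\le Cn^{2d+1}e^{2pu-4pu}=o(1).
\end{equation}

\subsection{Shifting the environment}
The second and third terms of \eqref{eq:M} come from a change of measure of the kind used in \cite{La,La2}.

\begin{lemma}\label{lem:shift}
For every integer $1\le t\le n/2$,
\[
-\log\bbP(L_n<-u)\le C\gL\,u^{2+\kappa/2}\,t^{\kappa/2-1}.
\]
\end{lemma}

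\begin{proof}
Set
\[
\phi(x):=\int_{|y|\le2w}Q(x-y)\dd y\ \Big/\int_{|y|\le w}Q(y)\dd y .
\]
This function is non-negative, and it is at least $1$ on $\{|x|\le w\}$. By \eqref{eq:Q}, its Cameron--Martin norm satisfies
\[
\|\phi\|^2=\iint_{|y|,|y'|\le2w}Q(y-y')\dd y\dd y'\ \Big/\Big(\int_{|y|\le w}Q(y)\dd y\Big)^2\le C\gL w^\kappa .
\]
Let $\tilde\go$ be obtained from $\go$ by subtracting $\frac{3u}{\gb t}\phi$ from $\go_1,\dots,\go_t$, and let $\tilde\bbP$ be its law. We have
\[
e^{L_n(\tilde\go)}\le e^{-3u}e^{L_n(\go)}+\mathcal O(\go).
\]
By \eqref{eq:use}, $\bbP(L_n>u)=o(1)$. Together with \eqref{eq:O}, this gives $\tilde\bbP(L_n<-u)\ge1/2$. By the Cauchy--Schwarz inequality,
\[
\frac14\le\bbP(L_n<-u)\,\bbE\Big[\Big(\frac{\dd\tilde\bbP}{\dd\bbP}\Big)^2\Big]=\bbP(L_n<-u)\exp\Big(\frac{9u^2\|\phi\|^2}{\gb^2t}\Big).
\]
Take logarithms. The term $\log4$ is absorbed by \eqref{eq:small}.
\end{proof}

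Taking $t=1$ and $t=\lfloor n/2\rfloor$ takes care of the last two terms of \eqref{eq:M}. In what follows, $\Theta$ denotes a quantity of the form $\exp(C\sqrt\gL\log\gL)$, where $C$ may change. It remains to prove that
\begin{equation}\label{eq:goal}
-\log\bbP(L_n<-u)\le\Theta N^{d+1},\qquad N:=N(n,u).
\end{equation}

\subsection{Choice of a scale}
We want cells in which all routes are unfavorable with probability bounded away from zero. This requires the fluctuations at the scale of a cell to dominate those at slightly smaller scales. We do not know that $s$ grows regularly, so we select a scale at which it does.

Let $\ell:=n/N$ and $K:=\lceil e^{\sqrt\gL}\rceil$. Call an integer $j\ge1$ {\sl good} if
\[
K^j\le\ell/\gL^3\qquad\text{and}\qquad s(K^{j-1})\le s(K^j)/\gL^3 .
\]
At most $\sqrt\gL$ values of $j$ satisfy the first condition.

Suppose that there is no good $j$. Then \eqref{eq:sreg} gives $s(\ell)\le\sqrt{K\gL^3}\,\gL^{3\sqrt\gL}s(1)\le\Theta$, so $u\le\Theta N$. Lemma \ref{lem:shift} with $t=\lfloor u/2\rfloor$ bounds the left-hand side of \eqref{eq:goal} by $C\gL u^{1+\kappa}\le\Theta N^{d+1}$, and we are done.

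Otherwise, let $j$ be the largest good value, and set
\[
m:=K^j,\qquad m':=K^{j-1},\qquad b:=s(m)/\gL,\qquad k:=\lceil8u/b\rceil,\qquad\rho:=\sqrt{m'b}.
\]
Then $b\ge\gL^2s(m')\ge\gL^2$. By the maximality of $j$, we have $s(\ell)\le\Theta s(m)$, as above. Since $u\ge b$,
\begin{equation}\label{eq:k}
k\le9\gL u/s(m)\le\Theta N .
\end{equation}
Moreover, $s(m)\ge\sqrt{m/\ell}\,s(\ell)$ and $u\ell/s(\ell)=n$. Hence
\begin{equation}
km\le9\gL n\sqrt{m/\ell}\le9n/\sqrt\gL\le n/2 .
\end{equation}

\begin{lemma}\label{lem:cell}
There is $c_0>0$ such that, for all balls $D,D'\subset\R^d$ of radius $\rho$,
\[
\bbP\Big(\sup_{x\in D,\,y\in D'}L_{0,m}(x,y)\le-b\Big)\ge c_0 .
\]
\end{lemma}

\begin{proof}
By shear invariance, we may center both balls at the origin. We may also use the time interval $[m',m'+m]$. Let $X$ be the supremum, and let $(x^*,y^*)$ be a maximizer chosen as a measurable function of the field $L_{m',m'+m}$.

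Apply Lemma \ref{lem:glue} to the times $0,m',m'+m,m+2m'$ and the points $0,x^*,y^*,0$. The quadratic terms add up to at most $3\rho^2/m'=3b$. Thus $L_{m+2m'}\ge X+R$, where
\[
R:=L_{0,m'}(0,x^*)+L_{m'+m,\,m+2m'}(y^*,0)+\gb\bar\go_{m'}(x^*)+\gb\bar\go_{m'+m}(y^*)-3b-C\gL .
\]
The four fields in $R$ are stationary and independent of $(x^*,y^*)$. By \eqref{eq:use},
\[
\bbE|R|\le C\gL^2s(m')+Cb\le Cb .
\]

On the other hand, $\gs:=\gs_{m+2m'}\ge c\,s(m)/\sqrt\gL=cb\sqrt\gL$, which exceeds $C_0$. Since $\bbE L_{m+2m'}\le0$, \eqref{eq:anti} gives $\bbP(L_{m+2m'}\le-c\gs)\ge c$. By Markov's inequality, $\bbP(|R|>c\gs/2)\le C/\sqrt\gL$. So $X\le-c\gs/2\le-b$ with probability at least $c/2$.
\end{proof}

\subsection{Making every cell unfavorable}
Use \eqref{eq:w} with $t=km$, and let $r_m$ be as in \eqref{eq:r}. Let $\mathcal E_0$ be the event that the following four conditions hold.
\begin{itemize}
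\item[(i)] $\mathcal O\le e^{-2u}$.
\item[(ii)] $\go_{im}(x)\le\gL$ for all $1\le i\le k$ and $|x|\le w$.
\item[(iii)] $Z_{km,n}(x,0)\le e^u$ for all $|x|\le w$.
\item[(iv)] $Z_{(i-1)m,im}(x,y)\le e^{-b}$ for all $1\le i\le k$ and all $|x|,|y|\le w$ with $|x-y|>r_m$.
\end{itemize}
Each condition fails with probability $o(1)$. For (i), this is \eqref{eq:O}. For the others we take a union bound over at most $n^C$ cubes or pairs of cubes. In (ii), each term is at most $Ce^{-c\gL^2}$. In (iii), we use \eqref{eq:sup} with $p=1/s(n)$, and each term is at most $Ce^{-\gL^5}$. In (iv), we use \eqref{eq:sup} with $p=1/s(m)$, and each term is at most $Ce^{-\gL^4/8}$. Hence $\bbP(\mathcal E_0)\ge1/2$.

It remains to treat the pairs with $|x|,|y|\le w$ and $|x-y|\le r_m$. Since $u\le kb/8$, we have
\[
w/\rho\le3k\sqrt K,\qquad r_m/\rho=\gL^{5/2}\sqrt K .
\]
So these pairs can be covered by at most $\Theta k^d$ products $D\times D'$ of balls of radius $\rho$. Let $\mathcal E_1$ be the event that $L_{(i-1)m,im}\le-b$ on each of these products, for each $i\le k$. All the events involved are decreasing in $\go$. By Pitt's theorem and Lemma \ref{lem:cell},
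\begin{equation}\label{eq:pitt}
\bbP(\mathcal E_0\cap\mathcal E_1)\ge\tfrac12\,c_0^{\,\Theta k^{d+1}} .
\end{equation}

On $\mathcal E_0\cap\mathcal E_1$, the inequality in (iv) holds for all $|x|,|y|\le w$, because $g_m\le1$. Apply \eqref{eq:CK} at the times $m,2m,\dots,km$ to the paths not counted in $\mathcal O$. This gives
\[
e^{L_n}\le\mathcal O+(2\pi n)^{d/2}\big((2w)^de^{\gb\gL-b}\big)^ke^u\le e^{-2u}+e^{-bk/2+u}\le e^{-2u}+e^{-3u}<e^{-u}.
\]
Here we used $b\ge\gL^2$ and $bk\ge8u$. Thus $\mathcal E_0\cap\mathcal E_1\subset\{L_n<-u\}$. Now \eqref{eq:goal} follows from \eqref{eq:k} and \eqref{eq:pitt}, and Theorem \ref{th:low} is proved. \qed

\section{Proof of the corollaries}\label{sec:cor}

\begin{proof}[Proof of Corollary \ref{cor:12}]
By Theorems \ref{th:up} and \ref{th:low}, it suffices to show that $M=N^{d+1}n^{o(1)}$. When $\kappa=d\ge2$, we have $M=\min(N^{d+1},u^{2+d/2})$. This settles the case $d\ge3$, and also the case $d=2$ because $N\le u$.

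Let $d=\kappa=1$. Apply Lemma \ref{lem:shift} with $u=s(n)\gL^5$ and $t=\lfloor n/2\rfloor$. By \eqref{eq:small}, its left-hand side is at least $1$. This yields $s(n)\ge n^{1/5}\gL^{-C}$ for all large $n$. By \eqref{eq:sreg}, it follows that $s(\ell)\ge\ell^{1/5}\gL^{-C}$ for all $1\le\ell\le n$.

For general $u$, we deduce $u=Ns(n/N)\ge N^{4/5}n^{1/5}\gL^{-C}$. That is, $N^2\le\gL^Cu^{5/2}n^{-1/2}$, which is what we need.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:exp}]
By Theorem \ref{th:var}, $\gs_n=n^{\chi+o(1)}$ if and only if $s(t)=t^{\chi+o(1)}$. For $p\le1$, the conditions $s(t)\le1/p$ and $\psi(p)\le1/t$ are equivalent. This proves the first assertion. The bound $\chi\le1/2$ follows from \eqref{eq:triv}.

If the exponent exists, then $s(t)=t^\chi n^{o(1)}$ uniformly in $1\le t\le n$. Equation \eqref{eq:N} gives $N(n,n^a)=n^{(a-\chi)/(1-\chi)+o(1)}$. Insert this in Theorems \ref{th:up} and \ref{th:low}.
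\end{proof}

\end{document}
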